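\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\mP{\mathbb{P}}
\def\mA{\mathbb{A}}
\def\mC{\mathbb{C}}
\def\mF{\mathbb{F}}
\def\mZ{\mathbb{Z}}
\def\ord{{\rm ord}}
\def\an{{\rm an}}
\def\hh{\widehat{h}}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{conj}[theor]{Conjecture}

\title{The dynamical Manin--Mumford and Bogomolov conjectures for split
polynomial maps in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the dynamical Manin--Mumford conjecture and the geometric dynamical
Bogomolov conjecture in characteristic $p>0$ for the endomorphisms of
$(\mP^1)^r$ given by $r$ polynomials of the same degree $d$, whenever $d$ is not
a power of $p$. Wildly ramified and inseparable polynomials are allowed. Both
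statements fail in every degree which is a power of $p$.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $K$ be
the function field of a smooth projective curve over $k$.

Let $f_1,\dots,f_r\in K(z)$ be rational maps of the same degree $d\geqslant2$ and
let $\Phi:=f_1\times\dots\times f_r$ act on $(\mP^1)^r$. We write $f^n$ for the
$n$-th iterate of a map $f$ and $\hh_f$ for its canonical height, and we put
$$
\hh(x_1,\dots,x_r):=\hh_{f_1}(x_1)+\dots+\hh_{f_r}(x_r).
$$
Subvarieties are closed, irreducible and defined over $\bar K$. A subvariety
$X\subseteq(\mP^1)^r$ is {\it small} if for every $\epsilon>0$ the points
$x\in X(\bar K)$ with $\hh(x)\leqslant\epsilon$ are Zariski dense in $X$. It is
{\it preperiodic} if the set $\{\Phi^n(X)\}_{n\geqslant0}$ is finite. A map is
{\it isotrivial} if it is conjugate over $\bar K$ to a map with coefficients in
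$k$. Polynomials will only be conjugated by affine maps.

In this setting, the dynamical Bogomolov conjecture of S.~Zhang takes the
following form (see \cite{Zhang} for the original conjecture, \cite{GTZ} for
the need to exclude algebraic groups and \cite{GV} for function fields).

\begin{conj}
Suppose that no $f_i$ is isotrivial or is a finite quotient of an affine self-map
of a one-dimensional algebraic group. Then every small subvariety of $(\mP^1)^r$
is preperiodic.
\label{conj}
\end{conj}

The dynamical Manin--Mumford conjecture asks for the same conclusion when $X$
contains a dense set of preperiodic points. We shall prove the two theorems
below, in which isotrivial factors are allowed.

\begin{theor}
Suppose that the $f_i$ are polynomials and that $d$ is not a power of $p$. Suppose
that $f_1,\dots,f_s\in k[z]$ and that $f_{s+1},\dots,f_r$ are not isotrivial,
where $0\leqslant s\leqslant r$. Then a subvariety $X$ is small if and only if,
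after a permutation of the last $r-s$ coordinates,
$$
X=X_0\times X_1\times\dots\times X_t,
$$
where $X_0\subseteq(\mP^1)^s$ is defined over $k$ and each of $X_1,\dots,X_t$ is a
point or a curve, preperiodic under the product of the corresponding $f_i$.

In particular, Conjecture \ref{conj} holds for polynomials whose degree is not a
power of $p$.
\label{bog}
\end{theor}

\begin{theor}
Let $F$ be any algebraically closed field of characteristic $p$ and let
$f_1,\dots,f_r\in F[z]$ have a common degree $d\geqslant 2$, which is not a power
of $p$. Suppose that $f_1,\dots,f_s\in\bar\mF_p[z]$ and that no other $f_i$ is
conjugate to an element of $\bar\mF_p[z]$. Then a subvariety of $(\mP^1_F)^r$
contains a dense set of preperiodic points if and only if it is a product as in
Theorem \ref{bog}, with $X_0$ defined over $\bar\mF_p$.
\label{mm}
\end{theor}

The condition on $d$ cannot be weakened. Let $d>1$ be a power of $p$, let
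$\theta\in K\setminus k$ and consider the additive polynomials $f=z^d+\theta z$
and $g=z^d+(\theta+1)z$. Their multipliers at $0$ show that they are not
isotrivial. They generate the same subring of ${\rm End}(\mathbb{G}_a)$, and the
infinitely many torsion points for the action of this ring are preperiodic under
both. However the $n$-th image of the diagonal under $f\times g$ is a subgroup of
$\mathbb{G}_a^2$ whose tangent at the origin has slope $(1+1/\theta)^n$. So the
diagonal is not preperiodic. We do not prove Conjecture \ref{conj} for the
remaining polynomials of $p$-power degree, nor for maps which are not polynomials.

In characteristic $0$, the two conjectures for split maps were proved by
D.~Ghioca, K.~Nguyen and H.~Ye (see \cite{GNY1,GNY2}; the Bogomolov conjecture is
there taken over number fields). Function fields of characteristic $0$ were
treated by N.~M.~Mavraki and H.~Schmidt \cite{MS}, and the invariant subvarieties
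of split polynomial maps had been classified by A.~Medvedev and T.~Scanlon
\cite{MedSc}. The proofs in \cite{GNY1,GNY2,MS} depend on the rigidity of the
symmetries of complex Julia sets, and so they do not carry over to
characteristic $p$.

In characteristic $p$, the results known to us mostly concern algebraic groups.
Examples are Scanlon's theorem on the torsion of Drinfeld modules \cite{Scanlon}
and the geometric Bogomolov conjecture for abelian varieties, proved by J.~Xie and
X.~Yuan \cite{XY}. For general maps, M.~Baker and L.~DeMarco \cite{BD} showed in
every characteristic that two maps with infinitely many common preperiodic points
have the same canonical height. This does not say whether the diagonal is
preperiodic. We know of no earlier proof of Theorem \ref{mm}, even for $r=2$ and
$p>d$.

We now outline the proof. The main case is that of a small curve $Z$ for a pair
$(f,g)$, with $f$ not isotrivial. Equidistribution provides integers $a,b>0$ such
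that the functions $\rho_n=g^n(y)^a/f^n(x)^b$ on $Z$ are bounded by $1$, at every
place, on most of the basin of infinity of $f$. At a point at infinity of $Z$, the
order of contact of $\rho_n$ with a constant grows either at least like $d^n$ or
like the $p$-part of $d^n$. In the second case, the product formula forces the
Schwarz lemma to be almost an equality at every place. This is impossible at a
place of bad reduction, because the logarithm of the absolute value of a rational
function has integral slopes, whereas the slopes of the Green function of $f$ have
denominators with unbounded prime-to-$p$ part (Lemmas \ref{discs} and
\ref{schwarz}). So we are in the first case, and an auxiliary polynomial then
bounds the degrees of all the images of $Z$ (Lemma \ref{aux}). Finally, there are
only finitely many small curves of bounded degree which are not fibres
(Lemma \ref{finite}), so two of these images coincide.

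Several ingredients are borrowed. The reduction to curves by slicing is a variant
of the method of Mavraki, Schmidt and R.~Wilms \cite{MSW}. The functions $\rho_n$
replace the B\"ottcher coordinates used in \cite{BD} and \cite{FG}, which in
general do not exist when $p$ divides $d$. The auxiliary polynomial is in the
spirit of Mahler's method, which was applied to B\"ottcher coordinates in
\cite{BB}.

\section{Proof of Theorem \ref{bog}}

From now on all the maps are polynomials of degree $d$, and $d$ is not a power of
$p$. We may replace $K$ by a finite extension whenever we wish. After conjugation,
we may therefore suppose that our polynomials are {\it normalised}, ie monic and
zero at the origin, and that the isotrivial ones lie in $k[z]$.

For a place $v$ of $K/k$, let $|\cdot|_v:=\exp(-\ord_v(\cdot))$ and let $\mC_v$ be
the completion of an algebraic closure of $K_v$. Analytic spaces are Berkovich
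spaces over $\mC_v$. Let $\bar L_f$ be ${\cal O}(1)$ with the canonical adelic
metric of $f$. It is nef, its height function is $\hh_f$ and $\bar L_f^2=0$. Let
$\mu_{f,v}:=c_1(\bar L_f)_v$. On $(\mP^1)^r$, let $\bar L_i$ be the pull-back of
$\bar L_{f_i}$ by the $i$-th coordinate $x_i$ and let $\bar L:=\sum_i\bar L_i$.

We shall use the following known results.

\begin{itemize}
\item[(H1)] Intersection numbers of the $\bar L_i$ against a subvariety $X$ are
$\geqslant0$, and $X$ is small if and only if $\bar L^{\dim X+1}\cdot X=0$. This
follows from Zhang's inequalities. For function fields, see \cite[\S4]{Gub1} and
\cite[\S5.3]{YZ}.
\item[(H2)] Let $V$ be a projective variety of dimension $e$ over $K$ and let
$\bar M$ be a nef adelic line bundle on $V$, with $M$ ample. Then the Galois orbits
of a generic net of points whose heights tend to $0$ equidistribute, at every place
$v$, to $c_1(\bar M)_v^e/\deg_M(V)$. See \cite{Gub2} and \cite{Faber}.
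\item[(H3)] If $X$ has dimension $e$ and $\tau$ is a section of $L_i$ which is not
zero on $X$, both defined over $K$, then (see \cite{CLT})
$$
\bar L_i\cdot\bar L^e\cdot X=\bar L^e\cdot{\rm div}(\tau|_X)
-\sum_v\int_{X_v^\an}\log\|\tau\|_v\,c_1(\bar L)_v^e.
$$
\item[(H4)] If the polynomial $f$ is not isotrivial, then the points where $\hh_f$
vanishes are exactly the preperiodic points. See \cite{Ben}.
\end{itemize}

Notice also that every $\hh_f$ vanishes at infinitely many points. For
$f\in k[z]$ these are the points of $\mP^1(k)$. Otherwise one may take the zeros of
the iterates of $f$ (see Lemma \ref{discs}).

We shall deduce Theorem \ref{bog} from two propositions.

\begin{prop}
Let $X$ be small and let $c\in\mP^1(\bar K)$ satisfy $\hh_{f_i}(c)=0$. Then every
irreducible component of $X\cap\{x_i=c\}$ is small.
\label{slice}
\end{prop}

Let $x,y$ be the coordinates on $(\mP^1)^2$. We call a curve $Z\subseteq(\mP^1)^2$
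{\it transverse} if neither $x$ nor $y$ is constant on it. Its {\it degree} is the
total degree of its equation in $x,y$.

\begin{prop}
Let $\Phi=f\times g$ and suppose that $f$ is not isotrivial.
\begin{itemize}
\item[\rm(a)] If there is a small transverse curve, then $g$ is not isotrivial.
\item[\rm(b)] If $Z$ is a small transverse curve, then the degrees of the curves
$\Phi^n(Z)$ are bounded.
\item[\rm(c)] To every small transverse curve $Z$ one can attach coprime integers
$a,b>0$ and an element $\beta\in k^*$, in such a way that:
\begin{itemize}
\item[--] the normalisation of $Z$ has a point where $x$ and $y$ have poles and
$y^a/x^b$ takes the value $\beta$;
\item[--] only finitely many $Z$ of a given degree have a given triple
$(a,b,\beta)$.
\end{itemize}
\end{itemize}
\label{curves}
\end{prop}

Proposition \ref{slice} is proved at the end of this section and Proposition
\ref{curves} in the next one. We first assume them and draw two consequences.

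Let $X$ be small. Call a set $I$ of indices {\it dependent} if the projection
$X\to(\mP^1)^I$ is not surjective, and call it a {\it circuit} if it is minimal
with this property.

\begin{lemma}
Let $X$ be small.
\begin{itemize}
\item[\rm(a)] Let $I$ be a circuit and let $i,j\in I$ be distinct. The image of $X$
in $(\mP^1)^I$ is defined by an irreducible polynomial $H$ involving all the
variables. There is a Zariski dense set of $c\in\mA^{I\setminus\{i,j\}}$ such that
$H(c,x_i,x_j)$ is not constant and all its irreducible factors define small
transverse curves for $f_i\times f_j$.
\item[\rm(b)] We have $X=X_0\times X'$, where $X_0\subseteq(\mP^1)^s$ and
$X'\subseteq(\mP^1)^{r-s}$.
\end{itemize}
\label{split}
\end{lemma}

\begin{proof}
(a) The first assertion follows from the minimality of $I$. By Gauss's lemma, $H$
stays irreducible over the field of rational functions in the variables other than
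$x_i,x_j$. Over that field, its coefficients as a polynomial in $x_j$ therefore
generate the unit ideal of the polynomial ring in $x_i$, and the same holds with
$i$ and $j$ exchanged. Specialising, we see that for $c$ in a dense open set the
polynomial $H(c,x_i,x_j)$ is not constant and has no non-constant factor in one
variable. Now take $c$ in this open set with coordinates of height $0$. Such points
are dense. The image of $X$ is small, so repeated use of Proposition \ref{slice}
shows that the factors define small curves.

(b) By (a) and Proposition \ref{curves}(a), no circuit meets both $\{1,\dots,s\}$
and $\{s+1,\dots,r\}$. So if $X_0$ and $X'$ are the two projections of $X$, then
$\dim X=\dim X_0+\dim X'$.
\end{proof}

\begin{lemma}
Let $\Phi=f\times g$, with $f$ not isotrivial. For every $N$, there are only
finitely many small transverse curves of degree $N$. Every small transverse curve
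is preperiodic.
\label{finite}
\end{lemma}

\begin{proof}
The images of a small transverse curve are small and transverse. So the second
statement follows from the first and from Proposition \ref{curves}(b).

Suppose that there are infinitely many small transverse curves $Z$ of degree $N$.
We shall pass to infinite subsets several times. The integers $a,b$ attached to $Z$
are at most $N$. By Proposition \ref{curves}(c), we may suppose that they are fixed
and that the elements $\beta=\beta(Z)$ are pairwise distinct. We may also suppose
that the equations $\sum c_{ij}x^iy^j$ of the curves have the same set $S$ of
monomials with non-zero coefficient.

Fix $N^2+N+1$ distinct elements of $\bar K$ where $\hh_f$ vanishes. The function
$y$ has at most $N$ poles on each $Z$. So we may suppose that, for $\nu:=N^2+1$
fixed elements $z_1,\dots,z_\nu$ among these, each $Z$ contains points
$(z_1,w_1),\dots,(z_\nu,w_\nu)$ of the affine plane. By Proposition \ref{slice},
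$\hh_g$ vanishes at all the coordinates of $w=w(Z):=(w_1,\dots,w_\nu)$.

By B\'ezout's theorem, the equation of $Z$ is, up to a scalar, the only linear
combination of the monomials in $S$ which vanishes at these $\nu$ points. By
Cramer's rule, we may therefore suppose that $c_{ij}=C_{ij}(w)$ for polynomials
$C_{ij}$ independent of $Z$. Let $S'\subseteq S$ consist of the monomials for which
$ai+bj$ is maximal and let $x^{i_0}y^{j_0}$ be the one with the least exponent of
$y$. Divide the equation of $Z$ by this monomial and evaluate at the point given by
Proposition \ref{curves}(c). We find that
$$
Q(w,\beta):=\sum_{x^iy^j\in S'}C_{ij}(w)\,\beta^{(j-j_0)/a}=0,
$$
while $Q(w(Z),\cdot)$ is not the zero polynomial.

The points $(w(Z),\beta(Z))$ have height $0$ for the map
$g\times\dots\times g\times z^d$, because $\beta(Z)\in k$. Let $X$ be an irreducible
component of their Zariski closure which contains infinitely many of them. Then $X$
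is small and its last coordinate is not constant. Since $g$ is not isotrivial, Lemma
\ref{split}(b) shows that $X=X'\times\mP^1$. But $Q$ vanishes on the affine part of
$X$. Hence $Q(w(Z),\cdot)=0$ for some $Z$, which is a contradiction.
\end{proof}

{\bf Proof of Theorem \ref{bog}} (assuming Propositions \ref{slice} and
\ref{curves}). Let $X$ be small and write $X=X_0\times X'$ as in Lemma \ref{split}.
Both factors are small. By Proposition \ref{slice} and induction on the dimension,
the points of height $0$ are dense in any small subvariety. So the $k$-points of
$X_0$ are dense in it and $X_0$ is defined over $k$.

We claim that a circuit $I\subseteq\{s+1,\dots,r\}$ has at most two elements.
Suppose that it contains two distinct indices $i,j$, and apply Lemma
\ref{split}(a). The curves which appear there have bounded degree, so by Lemma
\ref{finite} there are finitely many of them. One of them, say $Z$, thus appears for
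a dense set of $c$. Then $H$ vanishes on $\mA^{I\setminus\{i,j\}}\times Z$. Being
irreducible, $H$ is the equation of $Z$, and $I=\{i,j\}$.

A coordinate which is constant on $X'$ has height $0$, so its value is preperiodic
by (H4). On the other indices $>s$, algebraic dependence of two coordinates is an
equivalence relation. The projection $X_J$ of $X'$ to the coordinates in a class
$J$ is a curve. By the claim, a set of representatives of the classes is not
dependent. Comparing dimensions, we see that $X'$ is the product of the curves
$X_J$ and of the constant coordinates.

Fix $i\in J$. For $j\in J\setminus\{i\}$, the projection $Z_j$ of $X_J$ to the
coordinates $x_i,x_j$ is preperiodic by Lemma \ref{finite}. The $n$-th image of
$X_J$ is a component of the one-dimensional closed set defined by the conditions
$(x_i,x_j)\in(f_i\times f_j)^n(Z_j)$. There are finitely many such sets, so $X_J$
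is preperiodic.

Conversely, on a preperiodic curve, every point at which a given non-constant
coordinate is preperiodic has a finite orbit. So the points of height $0$ are dense
in any product of the stated form. \qed

{\bf Proof of Proposition \ref{slice}}. We may suppose that $x_i$ is not constant
on $X$ and that $X$ and $c$ are defined over $K$. Let $e:=\dim X$. Choose a generic
net in $X$ whose heights tend to $0$. Its image under $x_i$ is a net of the same
kind in $\mP^1$. Applying (H2) to both nets, we get
$$
(x_i)_*\big(c_1(\bar L|_X)_v^e\big)=\deg_L(X)\,\mu_{f_i,v}
$$
for every $v$. Let $\tau$ be a section of ${\cal O}(1)$ with divisor $c$. By (H3)
on $\mP^1$, we have
$$
\sum_v\int\log\|\tau\|_v\,\mu_{f_i,v}=\hh_{f_i}(c)-\bar L_{f_i}^2=0.
$$
Hence (H3) on $X$ and (H1) give
$$
\bar L^e\cdot{\rm div}(x_i^*\tau|_X)=\bar L_i\cdot\bar L^e\cdot X
\leqslant\bar L^{e+1}\cdot X=0.
$$
The divisor on the left is effective and its support is $X\cap\{x_i=c\}$. By (H1),
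all its components are small. \qed

\section{Proof of Proposition \ref{curves}}

Write $d=qm$, where $q\geqslant1$ is a power of $p$ and $m$ is prime to $p$. By
hypothesis $m>1$. We fix a prime $\ell$ dividing $m$.

We recall some facts about a normalised polynomial $f$ (see
\cite[chap.~10]{BR}). Let $R_{f,v}$ be the maximum of $1$ and of the absolute
values at $v$ of the zeros of $f$, and let
$$
G_{f,v}(z):=\lim_{n\to\infty}d^{-n}\log\max(1,|f^n(z)|_v).
$$
This is a continuous subharmonic function on $\mA^{1,\an}$, and
$G_{f,v}\circ f=d\,G_{f,v}$. We have $\hh_f=\sum_vG_{f,v}$ on $K$. Also
\begin{equation}
G_{f,v}(z)=\log|z|_v\ \text{ if }|z|_v>R_{f,v},\qquad
G_{f,v}(z)\leqslant\log R_{f,v}\ \text{ otherwise.}
\label{green}
\end{equation}
The basin $B_{f,v}:=\{G_{f,v}>0\}\cup\{\infty\}$ is open and connected, and
$G_{f,v}$ is harmonic on $B_{f,v}\setminus\{\infty\}$. The boundary $J_{f,v}$ of the
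basin is the support of $\mu_{f,v}$. If $f\in k[z]$, then $J_{f,v}$ is a single
point for all $v$. If $f$ is not isotrivial, then one of its coefficients has a pole
at some place $v$, and then $R_{f,v}>1$. We call a place with $R_{f,v}>1$
{\it bad}.

The proof rests on three lemmas. For the first one, let $v$ be a bad place, let $D$
be the closed disc $|z|_v\leqslant R_{f,v}$ and let $E_n:=f^{-n}(D)$. The sets $E_n$
decrease. Each is a finite disjoint union of closed discs, all of which are mapped
onto $D$ by $f^n$. Zeros are always counted with multiplicity.

\begin{lemma}
Let $n\geqslant1$. The set $E_n$ consists of at least $2^n$ discs. For one of them,
the number $M$ of zeros of $f^n$ in the disc satisfies $\ord_\ell(M)\leqslant d$.
The set $J_{f,v}$ is infinite.
\label{discs}
\end{lemma}

\begin{proof}
Let $\alpha$ be a zero of $f$ with $|\alpha|_v=R_{f,v}$ and let $D'$ be a disc of
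$E_{n-1}$. The disc $f^n(D')=f(D)$ has radius $R_{f,v}^d>R_{f,v}$. So each disc of
$E_n$ which meets $D'$ lies in a single residue class of $D'$.

Identify $D'$ with the unit disc and let $\phi$ be the reduction of
$f^{n-1}/\alpha$ on it. This is a non-constant polynomial over $k$. A zero of $\phi$
(resp.\ of $\phi-1$) of multiplicity $\delta$ corresponds to a residue class of
$D'$, which $f^{n-1}$ maps with degree $\delta$ onto the residue class of $0$
(resp.\ of $\alpha$) in $D$. Both $0$ and $\alpha$ are zeros of $f$. So this residue
class of $D'$ contains $\delta M_0$ zeros of $f^n$, where
$1\leqslant M_0\leqslant d$. In particular $D'$ contains at least two discs of
$E_n$, which gives the first statement.

The polynomials $\phi$ and $\phi-1$ are not both $\ell$-th powers. Indeed, if
$A^\ell-B^\ell=1$, then $A-\zeta B$ is constant for each of the $\ell$ distinct
$\ell$-th roots of unity $\zeta$, and so $A$ is constant. We may therefore choose
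$\delta$ prime to $\ell$. One of the discs of $E_n$ in the corresponding residue
class then satisfies $\ord_\ell(M)\leqslant\ord_\ell(M_0)\leqslant d$.

Finally, each disc of $E_n$ is connected. It contains a zero of $f^n$, where
$G_{f,v}=0$, and a point outside $E_{n+1}$, where $G_{f,v}>0$. So it meets
$J_{f,v}$.
\end{proof}

\begin{lemma}
Suppose that $f$ is not isotrivial. Let $C_v\geqslant\log R_{f,v}$ be real numbers,
almost all zero. There is no sequence $(U_n)_{n\gg0}$ of non-zero elements of $K(z)$
with the following two properties:
\begin{itemize}
\item[\rm(i)] for every $v$, we have $|U_n(z)|_v\leqslant1$ for all $z\in\mC_v$ such
that $d^nG_{f,v}(z)>C_v$;
\item[\rm(ii)] the order of vanishing $k_n$ of $U_n$ at $\infty$ is positive,
$k_n/d^n\to0$, and $\ord_\ell(k_n)$ is bounded.
\end{itemize}
\label{schwarz}
\end{lemma}

\begin{proof}
Suppose that there is such a sequence. The rational function
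$$
V_n(z):=U_n(z)^{d^n}f^n(z)^{k_n}
$$
has a value $V_n(\infty)\in K^*$ at infinity. It has no pole in
$\Omega_{n,v}:=\{d^nG_{f,v}>C_v\}\cup\{\infty\}$. On this set, define
$$
s_{n,v}:=d^{-n}\big(k_nC_v-\log|V_n|_v\big).
$$
By \eqref{green}, we have $\log|f^n|_v=d^nG_{f,v}$ on $\Omega_{n,v}$. Thus, away
from $\infty$,
\begin{equation}
s_{n,v}=-\log|U_n|_v-k_nG_{f,v}+k_nC_v/d^n.
\label{sn}
\end{equation}
Let $t>C_v$ be rational. By (i), we have $\log|V_n|_v\leqslant k_nt$ on the set
$\{\log|f^n|_v=t\}$. By the maximum principle, the same bound holds on the affinoid
$\{\log|f^n|_v\geqslant t\}\cup\{\infty\}$. Letting $t$ tend to $C_v$, we obtain
$s_{n,v}\geqslant0$. On the other hand, the product formula gives
$$
\sum_vs_{n,v}(\infty)=\frac{k_n}{d^n}\sum_vC_v.
$$
Hence $s_{n,v}(\infty)\to0$ for every $v$.

Now fix a bad place $v$ and drop it from the notation. By (ii) and Lemma
\ref{discs}, we can choose $j$ and a disc $\{|z-z_0|\leqslant r_0\}$ of $E_j$,
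containing $M$ zeros of $f^j$, such that
$$
k_nM/d^j\notin\mZ\quad\text{for all }n.
$$
Choose $r_2>r_1>r_0$ such that the disc $\{|z-z_0|\leqslant r_2\}$ meets no other
disc of $E_j$. For $\varrho\in[r_1,r_2]$, let $\xi_\varrho$ be the point given by
the supremum norm on $\{|z-z_0|\leqslant\varrho\}$. Outside $E_j$ we have
$G_f=d^{-j}\log|f^j|>d^{-j}\log R_f$. So the complement of $E_j$ is contained in
$\Omega_n$ when $n$ is large, which we now assume.

As a function of $\log\varrho$, the quantity $G_f(\xi_\varrho)$ is affine with slope
$M/d^j$. The quantity $\log|U_n(\xi_\varrho)|$ is piecewise affine with integral
slopes, and it is convex because $U_n$ has no pole outside $E_j$. By \eqref{sn},
$s_n(\xi_\varrho)$ is concave and all its slopes have absolute value at least
$d^{-j}$. It is therefore monotonic on one of the two halves of the interval. Being
non-negative, it satisfies
\begin{equation}
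\max_\varrho s_n(\xi_\varrho)\geqslant\tfrac12\,d^{-j}\log(r_2/r_1).
\label{lower}
\end{equation}

To get an upper bound, fix $\varrho$. The point $\eta:=f^j(\xi_\varrho)$ is given by
a disc $\{|z|\leqslant R'\}$ with $R'>R_f$. Let $W$ be the norm of $V_n$ along
$f^j$. It has no pole in $\{|z|\geqslant R'\}\cup\{\infty\}$, so
$|W(\infty)|\leqslant|W(\eta)|$. In other words,
$$
d^j\log|V_n(\infty)|\leqslant\sum_{f^j(\xi)=\eta}\deg_\xi(f^j)\,\log|V_n(\xi)|,
$$
where the local degrees $\deg_\xi(f^j)$ are positive integers with sum $d^j$. All
these points $\xi$ lie outside $E_j$, where $s_n\geqslant0$. Hence
$$
s_n(\xi_\varrho)\leqslant\sum_{f^j(\xi)=\eta}\deg_\xi(f^j)\,s_n(\xi)
\leqslant d^js_n(\infty).
$$
The right-hand side does not depend on $\varrho$ and tends to $0$. This contradicts
\eqref{lower}.
\end{proof}

The third lemma is purely algebraic. Given integers $a,b>0$ and non-constant
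functions $x,y$ on a curve, we write
$$
\rho_n:=g^n(y)^a/f^n(x)^b\qquad(n\geqslant0).
$$

\begin{lemma}
Let $a,b>0$ be coprime, let $N\geqslant1$ and let $\beta\in k^*$. There is a non-zero
Laurent polynomial $\Theta$ in two variables over $K$, whose exponents are bounded
independently of $\beta$, with the following property. Let $x,y$ be functions on a
smooth projective curve over $\bar K$, let $P$ be a point of the curve and let
$e\geqslant1$. Suppose that
$$
\ord_P(x)=-ae,\qquad\ord_P(y)=-be,\qquad\deg(x)\leqslant Ne,\qquad
\deg(y)\leqslant Ne
$$
and that
\begin{equation}
\ord_P(\rho_n-\beta^{d^n})\geqslant e\,d^n/q\quad\text{for all }n\geqslant0.
\label{fast}
\end{equation}
Then $\Theta(x,y)=0$.
\label{aux}
\end{lemma}

\begin{proof}
We first treat $x,y$ as variables. Choose integers $i,j$ with $ai+bj=-1$ and put
$\sigma:=x^iy^j$ and $\rho:=y^a/x^b$. Then $x=\sigma^{-a}\rho^j$ and
$y=\sigma^{-b}\rho^{-i}$. Since $m>1$, we can fix $n\geqslant1$ such that
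$$
\sqrt{m^n/q}>N(|i|+|j|+a+b).
$$
Let $T:=d^n/q$ and let
$$
\Psi:=\sigma^{abd^n}\big(g^n(y)^a-\beta^{d^n}f^n(x)^b\big)\in K[\sigma,\rho,\rho^{-1}].
$$
As $f$ and $g$ are monic, we have
$\Psi(0,\rho)=\rho^{jbd^n}(\rho^{d^n}-\beta^{d^n})$. This has a zero of order
exactly $q^n$ at $\rho=\beta$. So the ideal $(\sigma^T,\Psi)$ has colength at most
$Tq^n$ in the local ring of the plane at $(\sigma,\rho)=(0,\beta)$. It therefore
contains a non-zero polynomial $\Theta\in K[\sigma,\rho]$ of degree at most
$\sqrt{Tq^n}$ in each variable. We view $\Theta$ as a Laurent polynomial in $x,y$.

Now let $x,y,P,e$ be as in the statement. Then $\ord_P(\sigma)=e$. By \eqref{fast},
we have $\rho(P)=\beta$ and
$\ord_P(\Psi)=\ord_P(\rho_n-\beta^{d^n})\geqslant Te$. So $\Theta(x,y)$ vanishes to
order at least $Te$ at $P$. The number of its poles is at most
$$
\sqrt{Tq^n}\,(\deg\sigma+\deg\rho)\leqslant\sqrt{Tq^n}\,(|i|+|j|+a+b)Ne<Te,
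$$
because $T/q^n=m^n/q$. Hence $\Theta(x,y)=0$.
\end{proof}

{\bf Proof of Proposition \ref{curves}}. Let $Z$ be a small transverse curve and let
$Y$ be its normalisation. We enlarge $K$ so that $Y$, $x$, $y$ and the poles of $x$
and $y$ are defined over $K$.

{\it Step 1. The Julia sets.} Apply (H2) on $Y$ to $x^*\bar L_f$ and to
$y^*\bar L_g$, with the same net. We find that the measures $x^*\mu_{f,v}$ and
$y^*\mu_{g,v}$ are proportional. Taking supports, we get
\begin{equation}
x^{-1}(J_{f,v})=y^{-1}(J_{g,v})=:J_v
\label{julia}
\end{equation}
for all $v$. If $v$ is bad for $f$, then $J_{g,v}$ is infinite by Lemma \ref{discs}.
This proves (a).

{\it Step 2. The poles.} Let $P$ be a pole of $y$. By Proposition \ref{slice}, we
have $\hh_f(x(P))=0$. So either $x(P)=\infty$, or $G_{f,v}(x(P))=0$ for all $v$.
Thus, for every $v$, a pole of $y$ lying in $x^{-1}(B_{f,v})$ is a pole of $x$.

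We claim that $x$ and $y$ have a common pole. Let $v$ be bad for $f$ and let $O$ be a
connected component of $x^{-1}(B_{f,v})$. It is a component of
$Y^\an_v\setminus J_v$. The maps $x$ and $y$ are open and proper with finite fibres.
So $x(O)=B_{f,v}$ and $x(\partial O)=J_{f,v}$, which shows that $\partial O$ is
infinite. In the same way, by \eqref{julia}, $y(O)$ is a component of the complement
of $J_{g,v}$, and its boundary is infinite. Now $B_{g,v}\cup J_{g,v}$ is a closed
connected subset of the tree $\mP^{1,\an}$, so each component of its complement has
only one boundary point. Hence $y(O)=B_{g,v}$. So $O$ contains a pole of $y$, which
proves the claim.

Let $b/a>0$ be the maximum of $\ord_P(y)/\ord_P(x)$ over the poles $P$ of $x$,
written in lowest terms. The function $\rho_0=y^a/x^b$ is regular at these poles. Let
$\beta_P:=\rho_0(P)$. We call $P$ {\it dominant} if it achieves the maximum, ie if
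$\beta_P\neq0$. In that case $\ord_P(x)=-ae_P$ and $\ord_P(y)=-be_P$ for an integer
$e_P\geqslant1$. At every pole $P$ of $x$ we have $\rho_n(P)=\beta_P^{d^n}$.

{\it Step 3. A bound for $\rho_n$.} Let $v$ be any place and consider the function
$$
a\,G_{g,v}\circ y-b\,G_{f,v}\circ x
$$
on $x^{-1}(B_{f,v})$. By Step 2, it is subharmonic away from the poles of $x$. Near
such a pole it equals $\log|\rho_0|_v$ or $a\,G_{g,v}\circ y+b\log|1/x|_v$, according
to whether $y$ has a pole there or not. So it is subharmonic on the whole of
$x^{-1}(B_{f,v})$. By \eqref{julia}, it tends to $0$ at the boundary. The maximum
principle (see \cite{Thuillier}) gives
$$
a\,G_{g,v}\circ y\leqslant b\,G_{f,v}\circ x\quad\text{on }x^{-1}(B_{f,v}).
$$
Put $C_v:=\max(\log R_{f,v},\frac ab\log R_{g,v})$. At a point where
$d^nG_{f,v}(x)>C_v$, we deduce from \eqref{green} that
$$
a\log|g^n(y)|_v\leqslant a\max\big(d^nG_{g,v}(y),\log R_{g,v}\big)
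\leqslant b\,d^nG_{f,v}(x)=b\log|f^n(x)|_v.
$$
Thus
\begin{equation}
|\rho_n|_v\leqslant1\quad\text{wherever }d^nG_{f,v}(x)>C_v.
\label{bound}
\end{equation}
In particular $|\beta_P|_v\leqslant1$ for all $v$. Hence $\beta_P\in k$ for every
pole $P$ of $x$.

{\it Step 4. The order of contact.} For a pole $P$ of $x$, let
$$
\lambda_n(P):=\ord_P(\rho_n-\beta_P^{d^n})\in\{1,2,\dots,\infty\}.
$$
We shall show that $\lambda_n(P)\geqslant e_Pd^n/q$ for all $n\geqslant0$ and all
dominant $P$.

Let $P$ be dominant. Since $f$ and $g$ are monic, we have
$\ord_P(\rho_{n+1}-\rho_n^d)\geqslant e_Pd^n$. Since $m$ is prime to $p$ and
$\beta_P\neq0$, we also have
$$
\ord_P\big(\rho_n^d-\beta_P^{d^{n+1}}\big)
=q\cdot\ord_P\big(\rho_n^m-\beta_P^{md^n}\big)=q\lambda_n(P).
$$
So if $q\lambda_n(P)<e_Pd^n$ for some $n$, then $\lambda_{n+1}(P)=q\lambda_n(P)$ and
the same inequality holds for $n+1$. In that case we call $P$ {\it slow}. For a slow
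pole, $\lambda_n(P)/q^n$ is a positive rational number independent of $n$ for large
$n$.

At all the other poles of $x$, the ratio $\lambda_n(P)/d^n$ is bounded below by a
positive constant. For dominant poles this holds by definition. For the others we
have
$$
\lambda_n(P)\geqslant d^n\big(a\min(0,\ord_P(y))-b\,\ord_P(x)\big),
$$
and the term in brackets is positive.

Suppose that there is a slow pole. Let $\Sigma_n\subseteq k$ be the set of the values
$\beta_P^{d^n}$, where $P$ runs through the poles of $x$, and let
$$
u_n:=\prod_{\gamma\in\Sigma_n}(\rho_n-\gamma).
$$
Then $\ord_P(u_n)=\lambda_n(P)$ at every pole $P$ of $x$. Consider the characteristic
polynomial of $u_n$ for the finite extension $K(Y)/K(x)$. For the valuation of $K(x)$
at infinity, its roots have the valuations $\lambda_n(P)/|\ord_P(x)|$, each counted
$|\ord_P(x)|$ times. Since $q<d$, for large $n$ the least of these valuations is
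attained only at slow poles. So it equals $\kappa q^n$ and it is attained by exactly
$\iota$ roots, where the rational number $\kappa>0$ and the integer $\iota\geqslant1$
do not depend on $n$.

Let $U_n\in K(x)$ be the $\iota$-th elementary symmetric function of the roots.
Exactly one of its terms has minimal valuation. So $U_n$ is not zero and its order at
infinity is $k_n=\iota\kappa q^n$. As $\ell\neq p$ and $q<d$, condition (ii) of Lemma
\ref{schwarz} holds. Now let $z\in\mC_v$ satisfy $d^nG_{f,v}(z)>C_v$. Then $U_n(z)$ is
an elementary symmetric function of the values of $u_n$ on the fibre $x^{-1}(z)$,
counted with multiplicity. These values have absolute value at most $1$, by
\eqref{bound} and because $\Sigma_n\subseteq k$. So condition (i) holds too. This
contradicts Lemma \ref{schwarz}, and therefore no pole is slow.

{\it Step 5. Conclusion.} Choose a dominant pole $P$ and attach to $Z$ the triple
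$(a,b,\beta)$, where $\beta:=\beta_P$. Let $N$ be the degree of $Z$. By Step 4, the
hypotheses of Lemma \ref{aux} hold with $e=e_P$. So $Z$ is a component of the curve
defined by a non-zero Laurent polynomial which depends only on $f,g,a,b,\beta$ and
$N$. This proves (c).

For every $n$, the hypotheses also hold for the functions $f^n(x)$ and $g^n(y)$, with
the same $a,b,N$, with $e=e_Pd^n$ and with $\beta^{d^n}$ in place of $\beta$. The
exponents of $\Theta$ are bounded independently of $\beta$. So the degrees of the
curves $\Phi^n(Z)$ are bounded, which proves (b). \qed

\section{Proof of Theorem \ref{mm}}

Points over $\bar\mF_p$ are preperiodic for maps over $\bar\mF_p$. So the preperiodic
points are dense in any product of the stated form.

Conversely, let $X$ contain a dense set of preperiodic points. We may suppose that the
$f_i$ are normalised. The preperiodic points are algebraic over the field generated by
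the coefficients of the $f_i$, so we may replace $F$ by the algebraic closure of that
field. If $s=r$, there is nothing more to prove. Otherwise, choose for each $i>s$ a
coefficient $\theta_i\notin\bar\mF_p$ of $f_i$.

Let $k$ be maximal among the algebraically closed subfields of $F$ which contain no
$\theta_i$. We claim that $F$ has transcendence degree $1$ over $k$. If not, the
fields $\overline{k(\theta_i)}$ are finitely many proper $k$-subspaces of $F$, and
some $u\in F$ lies in none of them. By the exchange property, $\overline{k(u)}$
contains no $\theta_i$. This contradicts the maximality of $k$.

So $F=\bar K$, where $K$ is the function field of a curve over $k$. For $i>s$, the
polynomial $f_i$ is not isotrivial. Indeed, an affine map which conjugates an element
of $k[z]$ into a normalised polynomial has coefficients in $k$, whereas
$\theta_i\notin k$. Preperiodic points have height $0$, so $X$ is small and Theorem
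\ref{bog} applies. Finally, the preperiodic points of $f_1\times\dots\times f_s$ are
dense in $X_0$ and have coordinates in $\mP^1(\bar\mF_p)$. Hence $X_0$ is defined over
$\bar\mF_p$. \qed

{\bf Remark.} The proof of Theorem \ref{bog} also works when $k$ has characteristic
$0$, for every $d\geqslant2$, if one takes $q=1$. It then gives a proof of the
geometric Bogomolov conjecture for split polynomial maps which uses no complex
analysis.

\end{document}
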